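# Siegel Mock Modular Forms of Arbitrary Genus

Claude

*Autonomous unpublished manuscript*

Ikeda Lifts and Central Derivatives of $L$-Functions

**Abstract:** We lift harmonic weak Maaß forms of half-integral weight at most $1/2$ to harmonic weak Siegel Maaß forms of every genus. Up to algebraic numbers, the Fourier coefficients of the resulting Siegel mock modular forms are those of the formal Ikeda lift, which need not converge. In particular, every elliptic curve over $\mathbb Q$ yields a Siegel mock modular form of genus $n$ and weight $n/2$ whose transcendental coefficients detect nonvanishing central derivatives of twisted $L$-functions. Conversely, the coefficients of positive definite index of any Siegel mock modular form with algebraic singularities come from elliptic mock modular forms, up to algebraic numbers.

■ **Siegel mock modular forms** ■ **Ikeda lifts** ■ **Central derivatives of $L$-functions**

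MSC Primary 11F37. MSC Secondary 11F46, 11F50, 11F67.

The Fourier coefficients of mock modular forms were connected to elliptic curves by Bruinier and Ono [BO10]. To a newform of weight $2$ they attached a harmonic weak Maaß form of weight $1/2$, in the sense of [BF04]. Its non-holomorphic part records twisted central $L$-values, and a coefficient of its holomorphic part is transcendental precisely when a twisted central derivative is nonzero. Westerholt-Raum [WR15] introduced Siegel mock modular forms of genus $2$, using preimages of non-holomorphic Saito-Kurokawa lifts. His construction is cohomological, and it left open what their Fourier coefficients are. In this paper we construct Siegel mock modular forms in every genus and determine their coefficients modulo algebraic numbers.

Fix integers $n\ge2$ and $\ell\ge0$, and set $e(x)=\exp(2\pi i\operatorname{trace}(x))$. An elliptic harmonic weak Maaß form $f$ of weight $\frac12-\ell$ with cuspidal shadow $\xi_{1/2-\ell}f$ has an expansion

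$$f(\tau)=\sum_{D\gg-\infty}c^+(f;D)e(D\tau)+\sum_{D<0}c^-(f;D)\beta_1(D,y)e(D\tau),\qquad \beta_1(D,y)=\frac{\Gamma(\ell+\frac12,4\pi|D|y)}{\Gamma(\ell+\frac12)},$$

where $y=\Im\tau$. It has *algebraic principal parts* if, at every cusp, the coefficients $c^+$ of negative index are algebraic.

Let $Z=X+iY$ be the variable of the Siegel upper half space $\mathbb H^{(n)}$. We work in the weight $\sigma_\ell=\det^{n/2+\ell}\otimes(\mathrm{sym}^{2\ell})^\vee$, realized on homogeneous polynomials of degree $2\ell$ in $u\in\mathbb C^n$. Thus $\sigma_0$ is the scalar weight $n/2$. For a symmetric matrix $T$ we write $T[u]={}^tuTu$ and $T^\#$ for the adjugate. We call $T$ *Lorentzian* if it has signature $(n-1,1)$. Put

$$g_Y(\xi)=2^n\det(Y)^{1/2}e^{-4\pi Y[\xi]},\qquad \beta(T;Y,u)=\frac1{(2\ell)!}\int_{\Omega_T}\det(T+\xi\,{}^t\xi)^\ell\,\partial_u^{2\ell}g_Y(\xi)\,d\xi,$$

where $\partial_u=\sum u_i\partial_{\xi_i}$ and $\Omega_T=\{\xi\in\mathbb R^n:T+\xi\,{}^t\xi>0\}$.

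A *harmonic weak Siegel Maaß form* is a function $F=F^++F^-$ that transforms with weight $\sigma_\ell$ under a congruence subgroup, where $F^+$ is meromorphic and

$$F^-=\sum_{T\text{ Lorentzian}}c^-(F;T)\,\beta(T;Y,u)\,e(TZ).\tag{0.1}$$

Here $T$ runs through a lattice of rational matrices, and the $c^-(F;T)$ grow at most polynomially. We call $F^+$ a *Siegel mock modular form*. For $n=2$ and $k=2\ell+2$, this is the weight and the type of expansion in Section 4 of [WR15].

A meromorphic modular form is *algebraic* if it is a quotient of modular forms with algebraic Fourier coefficients. We say that $F$ has *algebraic singularities* if, near each point, it differs by a smooth function from an algebraic meromorphic modular form, of a level that is independent of the point. The Fourier coefficients $c^+(F;T)$ of $F^+$ are polynomials in $u$, and they depend on a chamber (see §1.1). Any algebraic meromorphic modular form may be added to $F$, so the meaningful quantity is the class of $c^+(F;T)$ modulo $\overline{\mathbb Q}[u]$. We denote congruence modulo $\overline{\mathbb Q}[u]$ by $\equiv$.

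Let $f$ as above have level $\Gamma_0(M)$, with $4\mid M$, and character $\chi$. Let $\rho:\mathrm{Sym}_n(\mathbb Z)\to\overline{\mathbb Q}$ be periodic modulo $M$, and assume that $\operatorname{ord}_2\det T$ is bounded on its support. For example, we can arrange that $16\mid M$ and take the indicator function of $16\nmid\det T$. Set

$$a^\pm(T)=\rho(T)\sum_{\substack{d^2\mid\det T\\ d>0,\ (d,M)=1}}\chi(d)\Big(\frac{-1}d\Big)^{\ell}d^{-\ell}\,\kappa(d,T)\;c^\pm\Big(f;\frac{\det T}{d^2}\Big),\tag{0.2}$$

and $a^\pm(T)=0$ if $T$ is singular or not integral. The rational numbers $\kappa(d,T)$ are defined in §2.1 by means of Siegel series, and $\kappa(1,T)=1$. Formula (0.2) is Kohnen's linear version [Koh02] of the Ikeda lift [Ike01], adapted to our weights and levels.

**Theorem I.** *(1) There is a harmonic weak Siegel Maaß form $F$ of genus $n$ and weight $\sigma_\ell$ with $c^-(F;T)=a^-(T)$ for all Lorentzian $T$.*

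*(2) Assume that $f$ has algebraic principal parts. Then $F$ can be chosen to have algebraic singularities and to satisfy, in every chamber,*

$$c^+(F;T)\equiv a^+(T)\,T^\#[u]^\ell\quad\text{if }T>0,\qquad c^+(F;T)\equiv0\quad\text{otherwise}.$$

*Its poles can be confined to the divisor of any prescribed nonzero algebraic cusp form of sufficiently large weight.*

*Remark.* The $c^+(f;D)$ are typically as large as $\exp(C\sqrt D)$, and for $n\ge3$ the quantity $\sqrt{\det T}$ is not $O(\operatorname{trace}T)$. So the formal Ikeda lift of a mock modular form cannot be expected to converge. Theorem I says that algebraic corrections to its coefficients make it mock modular. It applies in particular to mock theta functions, whose lifts have algebraic coefficients only.

We deduce the theorem of Bruinier and Ono in every genus.

**Corollary II.** *Let $G$ be a newform of weight $2$ for $\Gamma_0(N)$ with root number $w$. For every $n\ge2$ there are a harmonic weak Siegel Maaß form $F$ of genus $n$ and weight $n/2$ with algebraic singularities, and a constant $C\ne0$, with the following properties. Let $D\neq1$ be a fundamental discriminant that is prime to $N$ and a square modulo $4N$, and let $T\in\mathrm{Sym}_n(\mathbb Z)$ have determinant $-wD$.*

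*(1) If $T$ is Lorentzian, then $L(G,\chi_D,1)=C\sqrt{|D|}\,c^-(F;T)^2$.*

*(2) If $T>0$, then $c^+(F;T)$ is transcendental if and only if $L'(G,\chi_D,1)\neq0$.*

Our second theorem does not assume that $F$ is a lift. Let $e_n$ be the last standard basis vector.

**Theorem III.** *Let $F$ be a harmonic weak Siegel Maaß form with algebraic singularities. The class of $c^+(F;T)$ modulo $\overline{\mathbb Q}[u]$ does not depend on the chamber, and it vanishes unless $T\ge0$. For every rational $S>0$ of size $n-1$ and every $r\in\mathbb Q^{n-1}$ there is an elliptic harmonic weak Maaß form $h$ of weight $\frac12-\ell$ with algebraic principal parts, whose shadow is a holomorphic modular form, such that*

$$c^-(F;T)=c^-\Big(h;\frac{\det T}{\det S}\Big),\qquad c^+(F;T)(e_n)\equiv\det(S)^\ell\,c^+\Big(h;\frac{\det T}{\det S}\Big)\qquad\text{for all }T=\begin{pmatrix}S&r\\{}^tr&*\end{pmatrix}.$$

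Applied to the $\mathrm{GL}_n(\mathbb Z)$-translates of $F$, this describes the whole polynomial $c^+(F;T)$ for $T>0$.

*Remark.* For $\ell>0$ the analogue of Corollary II is open already in genus $1$; see Conjecture 9.15 of [Du26]. We do not settle it. Theorems I and III reduce the question in higher genus to that case.

Let us describe the proofs. In genus $2$, regularized theta lifts to $\mathrm O(2,3)$ are a source of expansions of the shape (0.2); see [Bor98; BF04]. That route is special to genus $2$. For part (1) of Theorem I we follow the strategy of Ikeda [Ike01] and Ikeda-Yamana [IY20] for holomorphic cusp forms: we check modularity on Fourier-Jacobi coefficients, and we interpolate the local identities from Siegel series. Lorentzian indices cause two difficulties. They produce Fourier-Jacobi coefficients of indefinite index, which we treat by means of Cohen-Kuznetsov series. They also produce degenerate indices, which the function $\rho$ allows us to avoid.

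For part (2) we subtract the formal Ikeda lift from $F^+$ and apply to the coefficients a $\overline{\mathbb Q}$-linear functional that kills $\overline{\mathbb Q}$. This removes the principal parts of all Fourier-Jacobi coefficients at once. What remains is a formal Siegel modular form. Such series converge automatically, as Bruinier and Westerholt-Raum [BR15] showed. We need a version that uses the expansion at one cusp only, and we prove it by Pollack's method [Pol24; Pol26].

Section 1 collects preliminaries. We construct the non-holomorphic parts in Section 2 and treat automatic convergence in Section 3. Section 4 contains the arithmetic of the meromorphic parts.

## 1 Preliminaries

**§1.1 Weights, growth, and algebraicity.** Let $\Gamma(N)\subset\mathrm{Sp}_n(\mathbb Z)$ be the principal congruence subgroup, always with $4\mid N$. Half-integral weights refer to $j(\gamma,Z)=\theta(\gamma Z)/\theta(Z)$, where $\theta(Z)=\sum_{x\in\mathbb Z^n}e(Z[x])$. In weight $\sigma_\ell$ we set

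$$(F|\gamma)(Z,u)=j(\gamma,Z)^{-n-2\ell}F\big(\gamma Z,(cZ+d)u\big),\qquad (F|U)(Z,u)=F({}^tUZU,U^{-1}u)$$

for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(4)$ and $U\in\mathrm{GL}_n(\mathbb Z)$.

A function has *polynomial growth* if it is $O((\|X\|+\|Y\|+\|Y^{-1}\|)^A)$ for some $A$, where $\|\cdot\|$ is the operator norm. This property is preserved by $\mathrm{Sp}_n(\mathbb R)$. A function is *tame* if it is polynomially bounded in $\|Y\|$ on every set where $X$ and $Y^{-1}$ are bounded. A periodic holomorphic function is tame if and only if its Fourier expansion is supported on $T\ge0$.

We use the following standard facts; see [FC90] and Sections 9 and 10 of [Shi00].

- In every genus and weight, the spaces of modular forms and of cusp forms for $\Gamma(N)$ have bases with algebraic Fourier coefficients. The action of $\mathrm{Sp}_n(\mathbb Q)$ preserves algebraicity.
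- For $n\ge2$, meromorphic modular forms are the rational sections of a vector bundle on $\Gamma(N)\backslash\mathbb H^{(n)}$. The variety and the bundle are defined over $\overline{\mathbb Q}$, and the algebraic forms are the sections defined over $\overline{\mathbb Q}$.
- Given a weight $\sigma$ and a point $Z$, there are arbitrarily large $k$ such that the values at $Z$ of cusp forms of weight $\sigma\otimes\det^k$ for $\Gamma(N)$ span the representation space.

A *chamber* is given by a matrix $Y_0>0$ such that $T\mapsto\operatorname{trace}(TY_0)$ is injective on rational symmetric matrices. The associated Fourier expansion is the one on $X+itY_0$ for large $t$. A nonzero modular form $\Phi$ has a single dominant term there. Hence $H/\Phi$ has an expansion for every periodic holomorphic $H$ supported on $T\ge0$, and it is obtained by formal division. We will see in §4.3 that $F^+$ is such a quotient whenever $F$ has algebraic singularities.

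Let $\Lambda$ be the space of $\overline{\mathbb Q}$-linear maps $\lambda:\mathbb C\to\overline{\mathbb Q}$ with $\lambda(1)=0$. They act on Fourier series coefficientwise. A series has algebraic coefficients if and only if every $\lambda\in\Lambda$ annihilates it.

**§1.2 Jacobi forms.** We write

$$Z=\begin{pmatrix}Z'&z\\{}^tz&\tau\end{pmatrix},\qquad T=\begin{pmatrix}S&r\\{}^tr&m\end{pmatrix},\qquad \xi=\begin{pmatrix}\xi'\\\xi_n\end{pmatrix},\qquad y=\Im\tau,\quad v=\Im z,\quad\delta=\det S.$$

If $\delta\ne0$, we put $\mu=S^{-1}r$ and $\Delta=m-S[\mu]=\det(T)/\delta$. The metaplectic double cover $\mathrm{Mp}_2(\mathbb R)$ of $\mathrm{SL}_2(\mathbb R)$ acts through the last coordinate, with factor of automorphy $j(\gamma,\tau)=\sqrt{c\tau+d}$. It fixes $\tilde Y=\Im Z'-v\,{}^tv/y$, and we have

$$g_Y(\xi)=g_{\tilde Y}(\xi')\;g_y(\xi_n+{}^t\xi'v/y).\tag{1.1}$$

Let $\Gamma^{(1)}(N)$ be the principal congruence subgroup of this $\mathrm{SL}_2$. Let $\Gamma^J(N)$ be generated by $\Gamma^{(1)}(N)$, the translations by $N\mathrm{Sym}_n(\mathbb Z)$, and the matrices $U=\left(\begin{smallmatrix}I&0\\ *&1\end{smallmatrix}\right)$ congruent to $I$ modulo $N$.

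The Fourier-Jacobi coefficient $F_S$ is the sum of all Fourier terms whose index has upper left block $S$. Passing from $F$ to $F_S$ commutes with the Jacobi group and preserves polynomial growth. For a function $\phi$ of index $S$ we define the *shift*

$$\phi^{[s]}(Z)=e^{2\pi s\operatorname{trace}S}\phi(X+iY_s),\qquad Y_s=Y+\operatorname{diag}(sI_{n-1},0).$$

It commutes with the Jacobi group and with products, and it fixes holomorphic functions.

A scalar holomorphic function $J$ of index $S>0$ and weight $k$ that is invariant under $\Gamma^J(N)$ has a theta decomposition $\sum h_r(\tau)\theta_r(Z)$ with $O_N(\delta)$ terms. The coefficient of $J$ at $T$ is that of $h_r$ at $\Delta$. The vector $(h_r)$ has weight $k-\frac{n-1}2$ for a unitary representation of $\Gamma^{(1)}(N)$ with congruence kernel. We call $J$ a holomorphic or weakly holomorphic Jacobi form if $(h_r)$ is a modular form of that kind. The first fact in §1.1 shows that for weakly holomorphic $J$ and $\lambda\in\Lambda$, the series $\lambda(J)$ is again a weakly holomorphic Jacobi form, and

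$$\lambda(J|\gamma)=\lambda(J)|\gamma\qquad\text{for all }\gamma\in\mathrm{Mp}_2(\mathbb Z).\tag{1.2}$$

**Lemma 1.1.** *The group generated by $\Gamma^J(N)$ and all $U$ congruent to $I$ modulo $N$ contains $\Gamma(N')$ for some $N'=N'(n,N)$.*

*Proof.* By conjugation, the group contains the lower unipotent matrices with entry $Nx\,{}^tx$ for all $x\in e_n+N(\mathbb Z^{n-1}\oplus0)$. These entries span a lattice of full rank. So the group meets every root group of $\mathrm{Sp}_n(\mathbb Z)$ nontrivially. It has finite index by [Tit76], and it is a congruence subgroup by [BMS67]. ∎

**§1.3 The analytic part of the Fourier coefficients.** Let $\mathrm L$ be $32\pi i$ times the $\overline Z$-derivative in the direction $(Yu)\,{}^t(Yu)$. This lowering operator raises the degree in $u$ by $2$. It commutes with the slash action, since $\Im(\gamma Z)(cZ+d)={}^t(c\overline Z+d)^{-1}Y$. Set

$$W_T^-=e(TZ)\int_{\Omega_T}\det(T+\xi\,{}^t\xi)^\ell g_Y(\xi)\,d\xi,$$

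and define $W_T^+$ by the same integral over $\mathbb R^n$. We regard both as functions of scalar weight $\frac n2+\ell$.

**Lemma 1.2.** *(1) We have $\mathrm L^\ell W_T^-=(2\ell)!\,\beta(T;Y,u)e(TZ)$ and $\mathrm L^\ell W_T^+=(2\ell)!\,T^\#[u]^\ell e(TZ)$.*

*(2) In genus $1$ we have $\beta(D;y,u)=\beta_1(D,y)u^{2\ell}$ for $D<0$. With the Maaß raising operator $\mathrm R$, starting in weight $\frac12-\ell$, there is a constant $c\neq0$ such that $W_D^+=c\,\mathrm R^\ell e(D\tau)$ for all $D$, and $W_D^-=c\,\mathrm R^\ell(\beta_1(D,y)e(D\tau))$ for $D<0$.*

*Proof.* Differentiation gives $\mathrm Lg_Y=\partial_u^2g_Y$. Part (1) follows, in the second case by partial integration and $\det(T+\xi\,{}^t\xi)=\det T+T^\#[\xi]$.

In genus $1$ put $s=4\pi y\xi^2$. By Rodrigues' formula, $y^{-\ell}g_y^{(2\ell)}(\xi)d\xi$ is a constant multiple of $\partial_s^\ell(s^{\ell-1/2}e^{-s})ds$. Partial integration shows that $\beta$ is proportional to $\beta_1u^{2\ell}$, and the limit $D\to0$ determines the constant.

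Up to a constant, $W_D^-$ is the $D$-th Fourier component in $\Re\tau$ of $y^{1/2}\tau^{-\ell-1}\overline\tau^{-1/2}$. So it is a Laplace eigenfunction of weight $\ell+\frac12$ with the same eigenvalue as $y^{1/2}$. The same holds for $W_D^+$, because $W_D^+=W_D^-$ for $D>0$ and $W_D^+e(-D\tau)$ is a polynomial in $D$. On this eigenspace $\mathrm R^\ell\mathrm L^\ell$ acts by a scalar, and evaluation on $y^{1/2}$ shows that it is nonzero. Now apply part (1). ∎

**Lemma 1.3.** *Let $T$ run through the Lorentzian matrices of a rational lattice, and put $\epsilon(T)=\exp(-\pi\|T\|/\|Y^{-1}\|)$. For a suitable $A$ the following holds.*

*(1) The function $\beta(T;Y,u)e(TZ)$ and its first derivatives are $O\big((\|T\|+\|Y\|+\|Y^{-1}\|)^A\epsilon(T)\big)$.*

*(2) Fix $Z$. If $S$ is not positive definite, then $\beta(T;Y_s,u)e(TZ)=O(s^{-1}\|T\|^A\epsilon(T))$ for $s\ge1$.*

*(3) The bound in (1) holds for $\beta(T;Y_s,e_n)e(TZ)$ uniformly in $s\geq0$. If $S>0$, then $\beta(T;Y_s,e_n)\to\delta^\ell\beta_1(\Delta,y)$ as $s\to\infty$.*

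*Proof.* For real $u$ we have $\partial_u^{2\ell}g_Y\ll Y[u]^\ell(1+Y[\xi])^\ell g_Y$. On $\Omega_T$,

$$2\operatorname{trace}(TY)+3Y_s[\xi]\ \ge\ \operatorname{trace}\big((T+\xi\,{}^t\xi)Y\big)+Y[\xi]\ \ge\ \|T\|/\|Y^{-1}\|.$$

Hence $|e(TZ)|g_{Y_s}(\xi)\ll\epsilon(T)\det(Y_s)^{1/2}e^{-\pi Y_s[\xi]}$ there. The integral of $\det(Y_s)^{1/2}e^{-\pi Y_s[\xi]}$ against a power of $Y_s[\xi]$ does not depend on $Y_s$. This yields (1), and also the bound in (3), since $Y_s[e_n]=y$. The limit follows from (1.1), whose first factor tends to the Dirac measure.

In case (2) we have $\delta\le0$, and $\det T$ is negative and bounded away from $0$. On $\Omega_T$ we get

$$1\ll|\det T|<T^\#[\xi]\le\delta\xi_n^2+O\big(\|T\|^{n-1}|\xi'||\xi|\big),$$

so that $s\ll\|T\|^{2n-2}Y_s[\xi]^2$. The $(\ell+1)$-th power of this inequality absorbs $Y_s[u]^\ell\ll s^\ell$ and gains the factor $s^{-1}$. ∎

In particular, any series (0.1) converges and has polynomial growth, as do its first derivatives.

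**§1.4 Preimages.** The next proposition takes the place of the sheaf cohomology in [WR15].

**Proposition 1.4.** *There is $k_0=k_0(n,\ell)$ with the following property. Let $F^-$ be a series (0.1) such that $F^-|\gamma-F^-$ is holomorphic for all $\gamma\in\Gamma(N)$. Let $\Phi\ne0$ be a cusp form for $\Gamma(N)$ of integral weight $k\ge k_0$. Then there is a holomorphic function $H$ of polynomial growth such that $H/\Phi+F^-$ is invariant under $\Gamma(N)$.*

*Proof.* The form $\Phi\,\overline\partial F^-$ is a $\overline\partial$-closed $(0,1)$-form on the complete Kähler manifold $\Gamma(N)\backslash\mathbb H^{(n)}$, with values in the bundle of weight $\sigma_\ell\otimes\det^k$. It is square integrable, since $\overline\partial F^-$ has polynomial growth and $\Phi$ decays exponentially at all cusps.

The curvature of a homogeneous bundle is bounded, and that of $\det$ is a positive multiple of the Kähler form. For $k\ge k_0$, the tensor product of our bundle with the anticanonical bundle is therefore uniformly Nakano positive. The $L^2$ existence theorem (Theorem VIII.6.1 of [Dem12]) provides a smooth, square integrable section $\hat H$ with $\overline\partial\hat H=\Phi\,\overline\partial F^-$. Put $H=\hat H-\Phi F^-$.

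The value $H(Z)$ is bounded by the $L^2$ mean of $H$ on the ball of radius $1/(2\|Y^{-1}\|)$ around $Z$. The elements of $\Gamma(N)$ that identify two points of this ball have polynomially bounded entries, so their number is polynomially bounded. Hence $H$ has polynomial growth. ∎

**Lemma 1.5.** *A meromorphic modular form $B$ with algebraic singularities is the sum of an algebraic meromorphic modular form and a holomorphic one.*

*Proof.* Regard $B$ as a rational section of a bundle $\mathbb V$. Its polar divisor $\mathcal D$ and its polar part, which is a section of $\mathbb V(\mathcal D)/\mathbb V$, agree locally with those of algebraic forms. So both are defined over $\overline{\mathbb Q}$. The polar part lies in the image of $\mathrm H^0(\mathbb V(\mathcal D))$ over $\mathbb C$, and hence also over $\overline{\mathbb Q}$. ∎

## 2 Non-holomorphic Ikeda lifts

**§2.1 Siegel series.** Fix $n'\ge n$ divisible by $4$ and an odd prime $p$. Let $\prod_pe_p$ be the character of the finite adeles $\mathbb A_f$ that restricts to $e(-x)$ on $\mathbb Q$. For a symmetric matrix $T$ over $\mathbb Z_p$ of size at most $n'$, set

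$$b(T,x)=\sum_{R\in\mathrm{Sym}_{n'}(\mathbb Q_p/\mathbb Z_p)}e_p\big(\operatorname{trace}((T\perp I)R)\big)\,(p^{-n'/2}x)^{\operatorname{ord}_p\mathrm{den}(R)},$$

where $\mathrm{den}(R)$ is the product of the denominators of the elementary divisors of $R$. This power series has constant term $1$. Its $i$-th coefficient is rational, is bounded by $p^{O(i)}$, and depends only on $T$ modulo $p^i$. We need three classical facts; see [Kit84], Theorem 13.6 of [Shi97], and [Kat99].

(a) Let $T$ be nonsingular of size $q$, and let $j$ be large and even. Up to a nonzero factor independent of $T$, the value $b(T,p^{-j})$ is the density of representations of $T$ by the sum of $q+2j$ squares over $\mathbb Z_p$.

(b) Let $T$ be nonsingular, and $\nu=\lfloor\frac12\operatorname{ord}_p\det T\rfloor$. Then $b(T,x)$ is the product of a rational function with constant term $1$, which depends only on the square class of $\det T$, and a polynomial $P$ with $P(1/(px))=(px^2)^{-\nu}P(x)$.

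(c) If $T$ has corank $1$, then $b(T,x)/b(0,x)$ is a polynomial. Here $0$ is the zero matrix of size $1$.

We define

$$\sum_{i\ge0}\kappa(p^i,T)(px)^i=\frac{b(T,x)}{b(0,x)}$$

and extend $\kappa(d,T)$ multiplicatively to odd $d$. It depends only on the $\mathrm{GL}_n$-class of $T$ modulo $d$, and it is bounded by a fixed power of $d$. In particular, $a^-(T)$ grows at most polynomially.

**Lemma 2.1.** *Let $T\in\mathrm{Sym}_n(\mathbb Z_p)$ have determinant $D\ne0$, and let $\nu$ be as in (b).*

*(1) We have $b(T,x)=\sum_{i=0}^\nu\kappa(p^i,T)(px)^i\,b(D/p^{2i},x)$.*

*(2) If $\delta\ne0$, there is $i_0$, depending only on $S$, such that $\kappa(p^i,T)=0$ for $i_0<i\le\nu$. If $p\nmid\delta$, we can take $i_0=0$.*

*Proof.* The series $x^ib(D/p^{2i},x)$ and $x^ib(0,x)$ agree modulo $x^{2\nu-i+1}$. So (1) holds modulo $x^{\nu+1}$. After division by the rational function in (b), both sides are polynomials that satisfy the functional equation in (b). Such a polynomial is determined by its class modulo $x^{\nu+1}$.

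For (2) we can assume that $\nu\ge\operatorname{ord}_p\delta$. Replacing $m$ by $m-D/\delta$ yields a matrix of corank $1$ that is congruent to $T$ modulo $p^\nu$. For fixed $S$ these matrices fall into finitely many classes, and (c) applies. If $p\nmid\delta$, then $T$ is equivalent to $D\perp I$, and $b(T,x)$ agrees with $b(0,x)$ modulo $x^{2\nu+1}$. ∎

**§2.2 The finite places.** Let $\mathcal H$ be the space of harmonic weak Maaß forms of weight $\frac12-\ell$ with cuspidal shadow, of all congruence levels. The preimage $\mathcal G\subset\mathrm{Mp}_2(\mathbb R)$ of $\mathrm{SL}_2(\mathbb Q)$ acts on it by $\gamma h=h|\gamma^{-1}$. This action preserves algebraicity of principal parts, and it extends to a smooth genuine representation of $\mathrm{Mp}_2(\mathbb A_f)$.

Write $\mathbf n(b)$ and $\mathbf n^-(c)$ for the canonical lifts of upper and lower unipotent matrices. For a quadratic form $Q$, let $\omega_Q$ be the Weil representation in which $\mathbf n(b)$ is multiplication by $e_p(bQ)$, or by $e(bQ)$ at the real place. Let $\gamma\mapsto\gamma^\delta$ be the automorphism that lifts conjugation by $\operatorname{diag}(1,\delta)$. Then

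$$\mathbf n(b)^\delta=\mathbf n(b/\delta),\qquad\mathbf n^-(c)^\delta=\mathbf n^-(c\delta),\qquad\omega_{\delta Q}(\gamma^\delta)=\omega_Q(\gamma).$$

Fix $S\in\mathrm{Sym}_{n-1}(\mathbb Z)$ with $\delta\ne0$. We let $\gamma$ act on $\mathcal H$-valued Schwartz functions $\Xi\in\mathcal H\otimes\mathcal S(\mathbb A_f^{n-1})$ by $\gamma^\delta\otimes\omega_S(\gamma)$, and likewise with any local representation in place of $\mathcal H$. Let $T(\mu,D)$ be the matrix with blocks $S$, $r=S\mu$, and $m=S[\mu]+D/\delta$. It has determinant $D$.

**Proposition 2.2.** *There is $\Xi_S\in\mathcal H\otimes\mathcal S(\mathbb A_f^{n-1})$ with $c^\pm(\Xi_S(\mu);D)=a^\pm(T(\mu,D))$ for all $\mu\in\mathbb Q^{n-1}$. It is fixed by $\Gamma^{(1)}(N)$ for an $N$ that does not depend on $S$. If $f$ has algebraic principal parts, then so do the values of $\Xi_S$.*

*Proof.* For $\varphi\in\mathcal S(\mathbb Q_p)$, let $[\varphi]$ be the average of the operators $\mathbf n(b)$, weighted by the Fourier transform of $\varphi$, that multiplies the $D$-th Fourier coefficient by $\varphi(D)$.

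For $p\nmid M$, let $V_p$ be the multiple of a lift of $\operatorname{diag}(p^{-1},p)$ that acts in the Weil representation of the unary form $t^2$ by $\varphi(t)\mapsto\varphi(t/p)$. The scalar factor is $p^{-1/2}\zeta$, where the Weil index $\zeta$ satisfies $\zeta^2=\big(\frac{-1}p\big)$. Write $f$ as $\theta^{1-2\ell}$ times a function of weight $0$ and character $\chi$. We find

$$\Big(\prod_pV_p^{\operatorname{ord}_pd}\Big)f=\chi(d)\Big(\frac{-1}d\Big)^\ell d^{-\ell}f(d^2\tau).$$

By linearity we can assume that $\rho=\prod_{p\mid M}\rho_p$, where $\rho_p$ is the indicator function of a residue class modulo $p^a$. For $\mu\in\mathbb Q_p^{n-1}$ define

$$O_p(\mu)=\sum_{i\le i_0}\big[\kappa(p^i,T(\mu,\cdot))\big]V_p^i\quad(p\nmid M),\qquad O_p(\mu)=\big[\rho_p(T(\mu,\cdot))\big]\quad(p\mid M),$$

where $\kappa$ and $\rho_p$ are zero on non-integral matrices. By Lemma 2.1(2), the function $\Xi_S(\mu)=\prod_pO_p(\mu_p)f$ has the required coefficients. Its values are algebraic linear combinations of translates of $f$, which proves the last claim. It remains to examine its level, one prime at a time.

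*Primes $p\nmid M$.* Let $K$ be the lift of $\mathrm{SL}_2(\mathbb Z_p)$. Let $\mathcal U$ be the universal genuine representation generated by a $K$-fixed vector $v_0$, obtained by compact induction. It suffices to show that $\mu\mapsto O_p(\mu)v_0$ is fixed by $K$ in $\mathcal U\otimes\mathcal S(\mathbb Q_p^{n-1})$.

Take a large even $j$, and put $x=p^{-j}$. The Siegel-Weil sections $\gamma\mapsto(\omega_Q(\gamma)\varphi)(0)$ of all quadratic spaces of dimension $2j+1$ and square determinant lie in a single principal series $I_j$. A section is determined by its Whittaker function, that is, by its Jacquet integrals viewed as a function of $D\in\mathbb Q_p$. For the section of $\varphi$, this is a nonzero constant times the density of the push-forward of $\varphi(t)dt$ under $Q$.

Map $\mathcal U$ to $I_j$ by sending $v_0$ to the section of the lattice $\mathbb Z_p^{2j+1}$ with the sum of squares. In its Weil representation, $V_p$ acts by $\varphi(t)\mapsto p^j\varphi(t/p)$. By (a), the Whittaker function of $[\varphi]V_p^iv_0$ is a fixed nonzero multiple of

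$$\varphi(D)\,(px)^i\,b(D/p^{2i},x),\tag{2.1}$$

understood as $0$ for $D\notin p^{2i}\mathbb Z_p$. By Lemma 2.1, the Whittaker function of $O_p(\mu)v_0$ is the same multiple of $b(T(\mu,D),x)$.

Now let $L=\mathbb Z_p^{n+2j}$ carry the sum of squares, and let $\mathbf t\in L^{n-1}$ have Gram matrix $S$. The indicator function of $L$ is a $K$-fixed vector of $\omega_{\mathbf t^\perp}\otimes\omega_S$. After scaling by $\delta$, the space $\mathbf t^\perp$ has square determinant. Passing to Siegel-Weil sections therefore yields a $K$-fixed vector $\Xi_{\mathbf t}\in I_j\otimes\mathcal S(\mathbb Q_p^{n-1})$. Its Whittaker function at $(\mu,D)$ is proportional to the density of those $t\in L$ for which $(\mathbf t,t)$ has Gram matrix $T(\mu,D)$.

The tuples $\mathbf t$ form finitely many orbits under the orthogonal group of $L$. Integration over them gives a linear combination of the $\Xi_{\mathbf t}$ whose Whittaker function is the density of representations of $T(\mu,D)$ by $L$. By (a), this combination is a nonzero multiple of the image of $\mu\mapsto O_p(\mu)v_0$. That image is thus fixed by $K$, for every large even $j$.

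Finally, the maps $\mathcal U\to I_j$ are jointly injective. By the Iwasawa decomposition, any element of $\mathcal U$ is a finite sum $\sum_{i\in\mathbb Z}[\varphi_i]V_p^iv_0$ with $\varphi_i$ supported on $p^{2i}\mathbb Z_p$. If all its images vanish, then for each $D\neq0$ the sum of the terms (2.1) vanishes identically in $x$. Looking at the lowest power of $x$, we see that all $\varphi_i$ are zero.

*Primes $p\mid M$.* Let $h\in\mathcal H$ be fixed by the stabilizer of $f$ at $p$. Let $\rho_p$ prescribe the classes of $r_0$ and $m_0$ for $r$ and $m$, and let $\varphi$ be the indicator function of $S\mu\in r_0+p^a\mathbb Z_p^{n-1}$. Its Fourier transform for the pairing $2\,{}^t\mu S\mu'$ is supported on $(2p^a)^{-1}\mathbb Z_p^{n-1}$. Since $S$ and $\delta$ are integral, there is $a'$, independent of $S$, such that $h\otimes\varphi$ is fixed by $\mathbf n^-(p^{a'}\mathbb Z_p)$ and by the diagonal matrices with entries in $1+p^{a'}\mathbb Z_p$.

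The element $\mathbf n(b)$ multiplies the coefficient at $(\mu,D)$ by $e_p(bm)$. So averaging over $\mathbf n(\mathbb Z_p)$ imposes $m\in\mathbb Z_p$. By the Iwahori factorization, this average of $h\otimes\varphi$ is fixed by the group of matrices that are upper unipotent modulo $p^{a'}$. We obtain $\mu\mapsto O_p(\mu)h$, unless it is zero, by further imposing $m\in m_0+p^a\mathbb Z_p$. This is achieved by a linear combination of the $\mathbf n(b)$ with $b\in p^{-a}\mathbb Z_p/\mathbb Z_p$. The result is fixed by an open subgroup that does not depend on $S$. ∎

**§2.3 The real place.** Assume that $S$ has signature $(n-1,0)$ or $(n-2,1)$. For $\Xi\in\mathcal H\otimes\mathcal S(\mathbb A_f^{n-1})$ set

$$E_S(\Xi)=\sum_{\mu\in\mathbb Q^{n-1}}\sum_D\Big(c^+(\Xi(\mu);D)\,T^\#[u]^\ell+c^-(\Xi(\mu);D)\,\beta(T;Y,u)\Big)e(TZ),\qquad T=T(\mu,D),$$

where *the terms with $c^+$ are omitted if $\delta<0$*. The series converges, because $S$ is fixed and $c^+\ll\exp(C\sqrt{|D|})$.

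**Proposition 2.3.** *We have $E_S(\gamma\Xi)|\gamma=E_S(\Xi)$ for all $\gamma\in\mathcal G$.*

*Proof.* By Lemma 1.2 it suffices to prove this for $\sum c^\pm(\Xi(\mu);D)W_T^\pm$ in weight $\frac n2+\ell$. Let $\varepsilon$ be the sign of $\delta$. Only those $\xi'$ with $S+\xi'\,{}^t\xi'>0$ contribute to the integrals, and for them $q=1+S^{-1}[\xi']$ has sign $\varepsilon$. Substitute $\xi_n=l(\mu,t)={}^t\xi'\mu+\sqrt{|q|}\,t$. Then

$$\det(T+\xi\,{}^t\xi)=\det(S+\xi'\,{}^t\xi')\,(\Delta+\varepsilon t^2).$$

Put $\mathcal I^+=\mathbb R$ and $\mathcal I^-=\{t:\Delta+\varepsilon t^2>0\}$. Call a function of $(\mu,t)\in\mathbb R^n$ a *Gaussian* if it is the exponential of a quadratic polynomial whose quadratic part has negative definite real part. For a Gaussian $\varphi$ define

$$\Theta(\Xi;\tau,\varphi)=\sum_{\mu,D,\pm}c^\pm(\Xi(\mu);D)\int_{\mathcal I^\pm}(\Delta+\varepsilon t^2)^\ell\,e\big((\Delta+\varepsilon t^2)\tau\big)\,\varphi(\mu,t)\,dt.$$

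This converges absolutely and locally uniformly in $\varphi$. By (1.1), our series is the integral of $\Theta(\Xi;\tau,\varphi_Z)$ against the $\mathcal G$-invariant measure $2\sqrt{|q|}\det(S+\xi'\,{}^t\xi')^\ell g_{\tilde Y}(\xi')d\xi'$, where

$$\varphi_Z(\mu,t)=\sqrt y\;e(SZ')\,e\big(2\,{}^t\mu Sz+Q(\mu,t)\tau\big)\exp\Big(-4\pi y\big(l(\mu,t)+{}^t\xi'v/y\big)^2\Big),\qquad Q=S[\mu]-\varepsilon t^2.$$

The form $Q$ has signature $(n-1,1)$, and the linear form $l$ has norm $S^{-1}[\xi']-q=-1$. So $\varphi_Z$ is Siegel's theta kernel, with elliptic variable, for the majorant $Q+2l^2$. It satisfies $\omega_Q(\gamma)\varphi_Z=j(\gamma,\tau)^{2-n}\varphi_{\gamma Z}$. The proposition is thereby reduced to the identity

$$\Theta\big(\gamma\Xi;\gamma\tau,\omega_Q(\gamma)\varphi\big)=j(\gamma,\tau)^{2\ell+2}\,\Theta(\Xi;\tau,\varphi)\tag{2.2}$$

for all Gaussians $\varphi$.

Both sides of (2.2) are holomorphic in the coefficients of $\log\varphi$, which range over a convex domain. It suffices to compare all derivatives at one Gaussian of our choice. We may thus assume that $\varphi=\varphi_1(\mu)\varphi_2(t)$, where $\varphi_2$ is a polynomial times a Gaussian that we are free to choose. Poisson summation shows that the sum over $\mu$ is invariant under $\omega_S$. We are left with (2.2) for a single $h\in\mathcal H$, acted on by $\gamma^\delta$, and for the unary form $-\varepsilon t^2$. We keep the notation $\Theta(h;\tau,\varphi_2)$ in this situation.

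*The case $\varepsilon=1$.* The Gaussian $\varphi_\tau=\sqrt y\,e(-\overline\tau t^2)$ satisfies $\omega(\gamma)\varphi_\tau=j(\gamma,\tau)\varphi_{\gamma\tau}$. By Lemma 1.2(2), $\Theta(h;\tau,\varphi_\tau)$ is a constant times $\mathrm R^\ell(h(\tau/\delta))$, which depends equivariantly on $h$ in weight $\ell+\frac12$. This is (2.2) for $\varphi_\tau$. Now apply $y^2\partial_{\overline\tau}$ repeatedly. It acts only on $\varphi_\tau$, and the $i$-th iterate multiplies $\varphi_\tau$ by an even polynomial of exact degree $2i$. This proves (2.2) for even polynomials. For odd ones both sides vanish.

*The case $\varepsilon=-1$.* Let $g(\tau)=\sum_Dc^-(h;D)\Delta^{\ell+1/2}e(\Delta\tau)$. Up to a constant, this is the value of $y^{1/2-\ell}\partial_{\overline\tau}h$ at $\overline\tau/\delta$. So $h\mapsto g$ is equivariant in weight $k=\ell+\frac32$. For $\varphi_{\tau,\alpha}=e(\tau t^2+2\alpha t)$, termwise integration over $t^2<\Delta$ gives

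$$\Theta(h;\tau,\varphi_{\tau,\alpha})=\sqrt\pi\,\ell!\sum_{a\ge0}\frac{(2\pi i\alpha^2)^a\,g^{(a)}(\tau)}{a!\,\Gamma(a+k)}.$$

This is the Cohen-Kuznetsov series of $g$. Under $(\tau,\alpha)\mapsto(\gamma\tau,\alpha/(c\tau+d))$ it is equivariant with the factor $(c\tau+d)^ke(c\alpha^2/(c\tau+d))$; see Section 5.2 of [Zag08]. On the other hand,

$$\omega(\gamma)\varphi_{\tau,\alpha}=j(\gamma,\tau)^{-1}e\big(-c\alpha^2/(c\tau+d)\big)\varphi_{\gamma\tau,\alpha/(c\tau+d)}.$$

So (2.2) holds for $\varphi_{\tau,\alpha}$. Differentiation at $\alpha=0$ yields it for all polynomials times $e(\tau t^2)$. ∎

**§2.4 A proof of Theorem I(1).** Let $F^-$ be the series (0.1) with coefficients $a^-(T)$. By Proposition 1.4 we have to show that $\overline\partial F^-$ is invariant under a congruence subgroup. Note that $F^-|U$ is the series attached to $T\mapsto\rho(U^{-1}T\,{}^tU^{-1})$.

The closure of the support of $\rho$ in $\mathrm{Sym}_n(\mathbb Z_2)$ is compact and consists of nonsingular matrices. For each of them there is $U\in\mathrm{GL}_n(\mathbb Z)$ such that the upper left block of $UT\,{}^tU$ is nonsingular, and the same $U$ works on a $2$-adic neighborhood. We multiply $M$ by a power of $2$, which does not change (0.2), and split $\rho$ into finitely many pieces. After a unimodular change of variables, we can then assume that $\delta\ne0$ on the support of $\rho$.

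Now $F^-_S=0$ unless $S$ has signature $(n-1,0)$ or $(n-2,1)$. In these cases $F_S^-$ differs from $E_S(\Xi_S)$ by a holomorphic function. Propositions 2.2 and 2.3 show that $\overline\partial F^-$ is invariant under $\Gamma^{(1)}(N)$. It is also invariant under integral translations and under all $U$ congruent to $I$ modulo $M$. Lemma 1.1 completes the proof. ∎

## 3 Automatic convergence

The argument in this section is a variant of Pollack's [Pol24]. It starts from a quantitative Sturm bound that is uniform in the representation.

**Lemma 3.1.** *Given $N$ and $k$, there is $C$ such that every holomorphic modular form $h=\sum c(\Delta)e(\Delta\tau)$ of weight $k$, for any unitary representation of $\Gamma^{(1)}(N)$ with finite image, satisfies*

$$\|c(\Delta)\|^2\le C(1+\Delta)^C\sum_{\Delta'\le C}\|c(\Delta')\|^2.$$

*Proof.* We can assume that $k\ge0$. All implied constants depend only on $N$ and $k$. For $\gamma\in\mathrm{Mp}_2(\mathbb Z)$, the function $\|h|\gamma\|$ is $N$-periodic, subharmonic, and bounded for $y\ge\frac12$. Its maximum there is attained on $y=\frac12$. Let $\mathfrak m$ be the largest of these finitely many maxima. Then $\mathfrak m\ll\sup_{y\ge2y_1}\|h\|$ for some $y_1>0$ that depends only on $N$.

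Reduction to the fundamental domain gives $\|h(\tau)\|\ll\mathfrak m(1+y^{-k})$. By Parseval's identity,

$$\sum_\Delta\|c(\Delta)\|^2e^{-4\pi\Delta y}\ll\mathfrak m^2(1+y^{-k})^2.\tag{3.1}$$

Coefficients whose indices are distinct modulo $\frac1N\mathbb Z$ are orthogonal. The Cauchy-Schwarz inequality within each class, and then (3.1) at $y=y_1$, give

$$\mathfrak m^2\ll\sum_\Delta\|c(\Delta)\|^2e^{-6\pi\Delta y_1}\ll\sum_{\Delta\le C}\|c(\Delta)\|^2+e^{-2\pi Cy_1}\mathfrak m^2.$$

For large $C$ the last term can be absorbed. Now use (3.1) with $y=1/(1+\Delta)$. ∎

**Proposition 3.2.** *Let $A=\sum_{T>0}A(T)e(TZ)$ be a scalar formal series with indices in $\frac1N\mathrm{Sym}_n(\mathbb Z)$. Assume that $A|U=A$ for $U$ congruent to $I$ modulo $N$. Assume further that for every $U\in\mathrm{GL}_n(\mathbb Z)$ and every $S>0$, the series $(A|U)_S$ is a holomorphic Jacobi form of weight $k$ for $\Gamma^J(N)$. Then $A$ is a modular form of weight $k$ for the group $\Gamma(N')$ of Lemma 1.1.*

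*Proof.* Let $\mathfrak a(x)$ be the supremum of $|A(T)|$ over $\det T\le x$. It is finite by reduction theory. Hermite's inequality for $T^{-1}$ shows that every $T$ is $\mathrm{GL}_n(\mathbb Z)$-equivalent to a matrix with $\delta\ll(\det T)^{1-1/n}$. Apply Lemma 3.1 to the theta components of the corresponding $(A|U)_S$. There are $O(\delta)$ scalar coefficients with $\Delta'\le C$, and they belong to matrices of determinant at most $C\delta$. Also $\Delta\ll\det T$. For suitable $C'$ and all large $x$ we obtain

$$\mathfrak a(x)\le x^{C'}\,\mathfrak a\big(x^{1-1/(2n)}\big).$$

Iteration gives $\mathfrak a(x)\ll x^{2nC'}$. So $A$ converges on $\mathbb H^{(n)}$, and it is modular by Lemma 1.1. ∎

## 4 Fourier coefficients of meromorphic parts

**§4.1 A proof of Theorem I(2).** Let $F^-$ be the series with coefficients $a^-(T)$, and let $\Phi\ne0$ be an algebraic cusp form of weight at least $k_0$. Choose a multiple $N$ of $M$ that is a level for $\overline\partial F^-$ and $\Phi$, and that serves in Proposition 2.2 for the finitely many $\mathrm{GL}_n(\mathbb Z)$-translates of $\rho$. Let $F=H/\Phi+F^-$ be given by Proposition 1.4. Consider the formal series

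$$\Psi=\sum_{T>0}a^+(T)\,T^\#[u]^\ell e(TZ),\qquad A=H-\Phi\Psi.$$

They are supported on $T\ge0$ and invariant under all $U$ congruent to $I$ modulo $N$. Fix $\lambda\in\Lambda$. Let $\Upsilon$ be an algebraic cusp form of level $N$ and weight $\sigma_\ell^\vee\otimes\det^k$, for any $k$, and write $\langle\cdot,\cdot\rangle$ for the duality pairing.

**Lemma 4.1.** *The series $\langle\Upsilon,\lambda(A)\rangle$ satisfies the assumptions of Proposition 3.2.*

*Proof.* Since we can replace $\rho$, $\Phi$, $H$, and $\Upsilon$ by their translates under $U$, it suffices to treat $U=I$. For integral $S>0$ abbreviate $E_S(\Xi_S)$ by $E_S=E_S^++F_S^-$, and put $E_S=0$ for non-integral $S$. This function is invariant under $\Gamma^J(N)$. The difference $E_S^+-\Psi_S$ consists of terms of negative determinant, whose coefficients are algebraic. Hence $\langle\Upsilon,\lambda(A)\rangle_S=\lambda(J)$, where

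$$J=\langle\Upsilon,H\rangle_S-\sum\big\langle(\Phi\Upsilon)_{S_1},E^+_{S_2}\big\rangle.$$

Here and below, an unmarked sum runs over the finitely many decompositions $S=S_1+S_2$ with $S_1,S_2>0$. In particular, $J$ is a holomorphic function. We have

$$\langle\Upsilon,\Phi F\rangle_S-\sum\big\langle(\Phi\Upsilon)_{S_1},E_{S_2}\big\rangle=J+\sum_{S_2\not>0}\big\langle(\Phi\Upsilon)_{S-S_2},F^-_{S_2}\big\rangle.$$

All shifts of the left hand side are invariant under $\Gamma^J(N)$. The shift fixes $J$, and by Lemma 1.3(2) the shift of the last sum tends to $0$ as $s\to\infty$. So $J$ is invariant under $\Gamma^J(N)$.

To examine the cusps, write $J=R-\sum\langle(\Phi\Upsilon)_{S_1},E_{S_2}\rangle$, where

$$R=\langle\Upsilon,H\rangle_S+\sum\big\langle(\Phi\Upsilon)_{S_1},F^-_{S_2}\big\rangle$$

has polynomial growth. Let $\gamma\in\mathrm{Mp}_2(\mathbb Z)$. By Proposition 2.3 we have $E_{S_2}|\gamma=E_{S_2}(\gamma^{-1}\Xi_{S_2})$. This is the sum of a tame function and the contribution $P^\gamma_{S_2}$ of the principal parts. The latter has algebraic coefficients, and $\Delta$ is bounded from below on its support. Consequently

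$$J|\gamma+\sum\big\langle(\Phi\Upsilon)_{S_1}|\gamma,\,P^\gamma_{S_2}\big\rangle$$

is holomorphic and tame, and so it is supported on $T\ge0$. This shows that $J$ is weakly holomorphic, with algebraic principal parts at all cusps. By (1.2), $\lambda(J)$ is a holomorphic Jacobi form. ∎

Thus every $\langle\Upsilon,\lambda(A)\rangle$ is a modular form for $\Gamma(N')$. Given a point $Z$, choose forms $\Upsilon$ whose values at $Z$ are a basis. By Cramer's rule, $\lambda(A)$ is the expansion, in any chamber, of a meromorphic modular form that is regular at $Z$. This form is determined by its expansion, so it does not depend on $Z$. We conclude that $\lambda(A)$ lies in the space $\mathcal M$ of holomorphic modular forms for $\Gamma(N')$ of the same weight as $\Phi F$.

The space $\mathcal M$ is independent of $\lambda$ and has a finite algebraic basis. Choose finitely many components of Fourier coefficients that are coordinates on $\mathcal M$. Subtract from $H$ the element of $\mathcal M$ that has the same coordinates as $A$. After this modification, $\lambda(A)\in\mathcal M$ has vanishing coordinates for every $\lambda$. Hence

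$$H-\Phi\Psi\quad\text{has algebraic coefficients.}\tag{4.1}$$

Division by $\Phi$ in any chamber yields the asserted congruences for $F^+=H/\Phi$.

Finally, given $Z$, choose an algebraic cusp form $\Phi'$ of level $N$ and weight at least $k_0$ with $\Phi'(Z)\neq0$. The same construction yields a form $F'$ of level $N'$ that is smooth near $Z$. By (4.1), the modular form $\Phi\Phi'(F-F')$ has algebraic coefficients. So $F$ has algebraic singularities. ∎

*Remark 4.2.* By Lemma 1.5, any other form with algebraic singularities and the same non-holomorphic part differs from $F$ by an algebraic meromorphic modular form and a holomorphic one, say $B$. If $\ell>0$, the theta components of $(B|U)_S(Z,e_n)$ have negative weight for all $U$ and $S>0$. So $B$ has no coefficients of positive definite index. For $\ell>0$ and $T>0$, the congruence in Theorem I therefore holds for every such form.

**§4.2 A proof of Corollary II.** We use Theorem 7.8 of [BO10]; see also [Bru13]. It provides a harmonic weak Maaß form $(f_r)_{r\bmod2N}$ of weight $\frac12$ for the Weil representation of $(\mathbb Z,-wNt^2)$, with cuspidal shadow and algebraic principal part, which has the following property. Let $D$ be as in the corollary and congruent to $r^2$ modulo $4N$, and let $c^\pm$ be the coefficients of $f_r$ at the exponent $-wD/(4N)$. If $wD>0$, then $L(G,\chi_D,1)=C\sqrt{|D|}\,(c^-)^2$. If $wD<0$, then $c^+$ is algebraic if and only if $L'(G,\chi_D,1)=0$.

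Let $f(\tau)=\sum f_r(4N\tau)$, where we sum over one square root $r$ of each square modulo $4N$. The exponents of different summands are incongruent modulo $4N$. The form $f$ has algebraic principal parts, and it has level $\Gamma_1(M)$ for some $M$ divisible by $16$. Decompose it according to characters, and apply Theorem I to each component, with $\ell=0$ and with $\rho$ the indicator function of $16\nmid\det T$. Let $F$ be the sum of the lifts.

If $\det T=-wD$, then $\rho(T)=1$ and only $d=1$ contributes to (0.2). Hence $c^-(F;T)=c^-$ for Lorentzian $T$, and $c^+(F;T)\equiv c^+$ for $T>0$. ∎

**§4.3 A proof of Theorem III.** Let $\mathcal C$ be the set of squares $\Phi=\Phi_0^2$ of nonzero algebraic cusp forms $\Phi_0$ of integral weight at least $k_0$ and arbitrary level. It is stable under $\mathrm{Sp}_n(\mathbb Q)$ and under $Z\mapsto Z/\nu$ for positive integers $\nu$.

Proposition 1.4, applied to $\Phi_0$, yields a function $H_0$. The meromorphic modular form $\Phi_0F^+-H_0$ has algebraic singularities. By Lemma 1.5 there is an algebraic meromorphic modular form $B_\Phi$ such that

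$$H_\Phi=\Phi\,(F^+-B_\Phi)$$

is holomorphic, has polynomial growth, and is supported on $T>0$. From now on we evaluate all functions at $u=e_n$. Then $F$ has scalar weight $\frac n2-\ell$ for the Jacobi group.

*Step 1: Completing the Fourier-Jacobi coefficients.* By Lemma 1.3(3), for $S>0$ the shifts of $F_S^-$ converge to

$$\psi_S^-=\delta^\ell\sum_{r,m}c^-(F;T)\beta_1(\Delta,y)e(TZ),$$

which has polynomial growth. Let $N$ be a level of $F$. For $\gamma\in\Gamma^J(N)$, the difference $\psi_S^-|\gamma-\psi_S^-=F_S^-|\gamma-F_S^-$ is holomorphic. So $\psi_S^-$ has a theta decomposition, and $\xi_{1/2-\ell}$ maps its components to a vector-valued modular form. That form is holomorphic at the cusps, because its coefficients grow polynomially.

The operator $\xi_{1/2-\ell}$ is surjective by Theorem 3.7 of [BF04], whose proof applies to any congruence subgroup. We can therefore complete $\psi_S^-$ to a $\Gamma^J(N)$-invariant function $\psi_S=\psi_S^++\psi_S^-$ whose theta components are harmonic weak Maaß forms. For $\gamma\in\mathrm{Mp}_2(\mathbb Z)$, let $P_S^\gamma$ be the contribution of their principal parts to $\psi_S|\gamma$. Then $\psi_S|\gamma-P_S^\gamma$ is tame. Put $\psi^+=\sum_{S>0}\psi_S^+$ and $P^\gamma=\sum_{S>0}P_S^\gamma$, as formal series.

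Set $J^\Phi=H_\Phi-\Phi\psi^+$. By Lemma 1.3, the shifts of $(\Phi(F-B_\Phi))_S$ converge to $(H_\Phi)_S+\sum\Phi_{S_1}\psi_{S_2}^-$. This limit is invariant and has polynomial growth. As in Lemma 4.1, each $J^\Phi_S$ is therefore a weakly holomorphic Jacobi form, and for $\lambda\in\Lambda$,

$$\lambda(J^\Phi)|\gamma+(\Phi|\gamma)\,\lambda(P^\gamma)\quad\text{is supported on }T\ge0.\tag{4.2}$$

*Step 2: Dividing by $\Phi$.* Order the indices $S$ by $\operatorname{trace}(SY_0')$, where $Y_0'>0$ is such that this map is injective on rational matrices. The quotient $\eta^\lambda=\lambda(J^\Phi)/\Phi$ is a formal series $\sum_S\eta_S^\lambda$ with meromorphic coefficients. It has finitely many terms below any bound. It does not depend on $\Phi$, because

$$\Phi'J^\Phi-\Phi J^{\Phi'}=\Phi\Phi'(B_{\Phi'}-B_\Phi)$$

has algebraic coefficients.

The poles of $\eta_S^\lambda$ lie on the divisor of the leading Fourier-Jacobi coefficient $\Phi_{S_0}$. The rational Jacobi group has dense orbits on the set of pairs $(\tau,z)$. Translating $\Phi$, we can move this divisor away from any given point. So all $\eta_S^\lambda$ are holomorphic.

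*Step 3: The series $A=\eta^\lambda|\gamma+\lambda(P^\gamma)$ is supported on $T\ge0$.* By (4.2), this holds for $\Phi A$, for all $\Phi\in\mathcal C$. Suppose that it fails for $A$, and let $S$ be the first index at which it fails. Then $\Phi_{S_0}A_S$ is supported on $T\ge0$, since the other terms of $(\Phi A)_{S_0+S}$ involve only earlier coefficients of $A$.

Choose an index $T$ of $A_S$ and $x\in\mathbb R^n$ with $T[x]<0$, such that the coordinates of $x$ are linearly independent over $\mathbb Q$. Consider $Y=I+t\,x\,{}^tx$ for $t\to\infty$. There $\Phi_{S_0}$ has a single dominant term, so that $|\Phi_{S_0}(Z/\nu)|\gg_\nu e^{-ct/\nu}$ uniformly in $X$, with $c$ independent of $\nu$. Applying the previous paragraph to $\Phi(Z/\nu)$, we get $A_S\ll_\nu e^{ct/\nu}$ for every $\nu$. But the $T$-th term of $A_S$ grows like $e^{2\pi|T[x]|t}$. This is a contradiction.

*Step 4: Conclusion.* In every chamber we have

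$$\lambda(F^+)=\lambda(H_\Phi)/\Phi=\eta^\lambda+\lambda(\psi^+).\tag{4.3}$$

The right hand side does not depend on the chamber, and it is supported on $T\ge0$ by Step 3. This proves the first assertion of the theorem at $u=e_n$. Replacing $F$ by $F|U$, we obtain it at all primitive $u\in\mathbb Z^n$, and hence in general.

Fix $S>0$. By Step 3, $\eta_S^\lambda$ is a weakly holomorphic Jacobi form whose principal part at $\gamma$ is $-\lambda(P_S^\gamma)$. Its coefficients are algebraic by (4.3). It is computed from finitely many coefficients of $J^\Phi$, so it depends linearly on the restriction of $\lambda$ to a finite dimensional subspace of $\mathbb C/\overline{\mathbb Q}$. Let $\alpha_i$ represent a basis of this subspace, let $\lambda_i\in\Lambda$ be dual to it, and put $\eta_S=\sum_i\alpha_i\eta_S^{\lambda_i}$. Then $\lambda(\eta_S)=\eta_S^\lambda$ for all $\lambda\in\Lambda$.

It follows that $\psi_S+\eta_S$ has algebraic principal parts at all cusps. Its non-holomorphic part is $\psi_S^-$, and by (4.3) its holomorphic part is congruent to $F_S^+$ modulo algebraic numbers. The theta components of $\delta^{-\ell}(\psi_S+\eta_S)$ are the required forms $h$. ∎

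## References

[BF04] J. H. Bruinier and J. Funke. On two geometric theta lifts. *Duke Math. J.* 125 (2004).

[BMS67] H. Bass, J. Milnor, and J.-P. Serre. Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\ge3$) and $\mathrm{Sp}_{2n}$ ($n\ge2$). *Publ. Math. IHÉS* 33 (1967).

[BO10] J. H. Bruinier and K. Ono. Heegner divisors, $L$-functions and harmonic weak Maass forms. *Ann. of Math.* 172 (2010).

[Bor98] R. E. Borcherds. Automorphic forms with singularities on Grassmannians. *Invent. Math.* 132 (1998).

[BR15] J. H. Bruinier and M. Westerholt-Raum. Kudla's modularity conjecture and formal Fourier-Jacobi series. *Forum Math. Pi* 3 (2015).

[Bru13] J. H. Bruinier. Harmonic Maass forms and periods. *Math. Ann.* 357 (2013).

[Dem12] J.-P. Demailly. *Complex analytic and differential geometry.* Online book, 2012.

[Du26] T. Du. Modularity of Heegner cycles and arithmetic inner products on Kuga-Sato varieties. arXiv:2611.31153.

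[FC90] G. Faltings and C.-L. Chai. *Degeneration of abelian varieties.* Springer, 1990.

[Ike01] T. Ikeda. On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$. *Ann. of Math.* 154 (2001).

[IY20] T. Ikeda and S. Yamana. On the lifting of Hilbert cusp forms to Hilbert-Siegel cusp forms. *Ann. Sci. Éc. Norm. Supér.* 53 (2020).

[Kat99] H. Katsurada. An explicit formula for Siegel series. *Amer. J. Math.* 121 (1999).

[Kit84] Y. Kitaoka. Dirichlet series in the theory of Siegel modular forms. *Nagoya Math. J.* 95 (1984).

[Koh02] W. Kohnen. Lifting modular forms of half-integral weight to Siegel modular forms of even genus. *Math. Ann.* 322 (2002).

[Pol24] A. Pollack. Automatic convergence for Siegel modular forms. arXiv:2408.16392.

[Pol26] A. Pollack. Automatic convergence for holomorphic modular forms. arXiv:2603.00838.

[Shi97] G. Shimura. *Euler products and Eisenstein series.* Amer. Math. Soc., 1997.

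[Shi00] G. Shimura. *Arithmeticity in the theory of automorphic forms.* Amer. Math. Soc., 2000.

[Tit76] J. Tits. Systèmes générateurs de groupes de congruence. *C. R. Acad. Sci. Paris Sér. A* 283 (1976).

[WR15] M. Westerholt-Raum. Harmonic weak Siegel Maaß forms I. arXiv:1510.03342.

[Zag08] D. Zagier. Elliptic modular forms and their applications. In: *The 1-2-3 of modular forms.* Springer, 2008.
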